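\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pw}{^{[p-1]}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Pointwise convergence for nonlinear heat equations]{Stein's maximal theorem and pointwise convergence to the initial data for nonlinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

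\begin{abstract}
We consider the gradient flow $\{S_t\}$ of a nonlinear Dirichlet form on an arbitrary $\sigma$-finite measure space. If the form is even, we prove that $\sup_{t>0}|S_tf|$ is bounded on $L^p$ for $1<p<\infty$, with a constant depending only on $p$. We also prove that $S_tf$ converges almost everywhere, to $f$ as $t\to0$ and to a limit as $t\to\infty$. For $f\in L^1$ we obtain the weak type inequality and almost everywhere convergence for the time averages. These are the theorems of Stein and of Hopf, Dunford and Schwartz, without linearity. They apply to the heat flow of every metric measure space, and to a wide class of quasilinear and nonlocal equations. If the form is not even, they can fail for bounded data. In contrast, we show that the smoothing estimate $\|t\,\partial_tS_tf\|_p\le C_p\|f\|_p$, $1<p<\infty$, holds for all nonlinear Dirichlet forms.
\end{abstract}

\maketitle
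\tableofcontents

\section{Introduction}

Let $(\cX,\mu)$ be a $\sigma$-finite measure space and let $L^p=L^p(\cX,\mu)$ be the real Lebesgue spaces. Given a convex energy $\cE:L^2\to[0,\infty]$ with subdifferential $\partial\cE$, the associated \textit{\textbf{heat equation}} is
\begin{equation}\label{heat}
\begin{cases}
\partial_tu+\partial\cE(u)\ni0\\
u(x,0)=f(x)
\end{cases},\qquad (x,t)\in\cX\times\R_+ .
\end{equation}
We write $u(x,t)=S_tf(x)$ for its solution. The semigroup $\{S_t\}$ is linear only if $\cE$ is quadratic. The natural Dirichlet energy of a metric measure space is in general not quadratic, so the heat flow of such a space is nonlinear and has no heat kernel. We ask whether
\[
\lim_{t\to0}u(x,t)=f(x)\quad\text{for almost every }x
\]
nevertheless holds for all $f\in L^p$.

Let $\cC$ be the class of nondecreasing $1$-Lipschitz functions $\theta:\R\to\R$ with $\theta(0)=0$. We use the following conditions.

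\begin{assumption}\label{A}
The functional $\cE:L^2\to[0,\infty]$ has these properties.
\begin{itemize}
\item[(i)] (convexity) $\cE$ is convex, lower semicontinuous and finite on a dense set, and $\cE(0)=0$.
\item[(ii)] (Markov property) For all $u,v\in L^2$ and $\theta\in\cC$,
\begin{equation}\label{markov}
\cE\big(u-\theta(u-v)\big)+\cE\big(v+\theta(u-v)\big)\le\cE(u)+\cE(v).
\end{equation}
\item[(iii)] (symmetry) There is $\sigma\in(0,1]$ such that $\cE(-\sigma u)\le\cE(u)$ for all $u\in L^2$.
\end{itemize}
\end{assumption}

A functional satisfying (i) and (ii) is called a \textit{\textbf{nonlinear Dirichlet form}}. Condition (ii) is the usual way of saying that \eqref{heat} obeys the comparison and maximum principles \cite{BP,BC91,CG}. Condition (iii) holds with $\sigma=1$ when $\cE$ is even.

Under (i) and (ii), each $S_t$ extends to a contraction of $L^p$, $1\le p<\infty$ (see Section~\ref{pre}). For $1<p<\infty$, Theorem~\ref{T-smooth} below gives a representative of $S_tf(x)$ that is continuous in $t>0$ for almost every $x$, and we always use it. For $p=1$ we use a jointly measurable representative. The \textit{\textbf{maximal operators}} of the flow are
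\[
H^*f(x)=\sup_{t>0}|S_tf(x)|,\qquad A^*f(x)=\sup_{t>0}\frac1t\int_0^t|S_sf(x)|\,ds .
\]
For a real function $g$ on a subset of $\R$ and $\delta>0$, the \textit{\textbf{jump count}} $N_\delta(g)$ is the supremum of all $N$ for which there are $s_1<t_1\le s_2<t_2\le\dots\le s_N<t_N$ with $|g(t_i)-g(s_i)|>\delta$ for every $i$. We write $N_\delta(u)$ for the function $x\mapsto N_\delta(u(x,\cdot))$.

\begin{theorem}\label{T-main}
Let $\cE$ satisfy Assumption~\ref{A} and let $u(\cdot,t)=S_tf$. The following hold, with constants depending only on $p$ and $\sigma$.
\begin{enumerate}
\item If $1<p<\infty$ and $f\in L^p$, then $\|H^*f\|_p\le C\|f\|_p$.
\item If $1<p<\infty$ and $f\in L^p$, then for almost every $x$
\[
\lim_{t\to0}u(x,t)=f(x),\qquad\text{and}\qquad\lim_{t\to\infty}u(x,t)\ \text{exists}.
\]
\item If $1<p\le2$ and $f\in L^p$, then $\sup_{\delta>0}\|\delta N_\delta(u)^{1/2}\|_p\le C\|f\|_p$.
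\item If $f\in L^1$, then $\mu\{A^*f>\lambda\}\le C\|f\|_1/\lambda$ for all $\lambda>0$. Moreover, there is $f_\infty\in L^1$ such that for almost every $x$
\[
\lim_{t\to0}\frac1t\int_0^t|u(x,s)-f(x)|\,ds=0,\qquad
\lim_{t\to\infty}\frac1t\int_0^t|u(x,s)-f_\infty(x)|\,ds=0 .
\]
\end{enumerate}
\end{theorem}

The second result does not use symmetry. For quadratic $\cE$ it is equivalent to Stein's theorem that symmetric Markov semigroups are bounded analytic on $L^p$.

\begin{theorem}\label{T-smooth}
Let $\cE$ be a nonlinear Dirichlet form, $1<p<\infty$ and $f\in L^p$. Then $t\mapsto S_tf$ is locally Lipschitz from $(0,\infty)$ to $L^p$, and
\[
\|\partial_tS_tf\|_p\le\frac{C_p}{t}\,\|f\|_p\quad\text{for almost every }t>0,
\]
where $C_p$ depends only on $p$.
\end{theorem}

The third result shows that condition (iii) cannot be removed from Theorem~\ref{T-main}.

\begin{theorem}\label{T-counter}
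There are a probability space $(\cX,\mu)$ and a nonlinear Dirichlet form $\cE$, with $\cE(cu)=c^2\cE(u)$ for $c>0$, having the following property. For every $\varepsilon>0$ there is a set $E$ with $\mu(E)<\varepsilon$ such that
\[
\limsup_{t\to0}\frac1t\int_0^tS_s\chi_E\,ds=\limsup_{t\to\infty}\frac1t\int_0^tS_s\chi_E\,ds=1\quad\text{almost everywhere}.
\]
\end{theorem}

Since $\|S_t\chi_E\|_1<\varepsilon$, all four conclusions of Theorem~\ref{T-main} fail for this form.

\subsection{Prior work, motivation and new contribution}
Hartzstein, Torrea and Viviani \cite{HTV} determined the weighted spaces $L^p_v(\R^n)$ on which the heat semigroup converges almost everywhere to the data. Bhimani, Biswas and Dalai \cite{BBD} placed this result and many of its successors in one framework, built on a doubling metric measure space and three conditions on the heat kernel. They also treated a semilinear equation through Duhamel's formula, and asked for similar results for other nonlinear heat equations. That paper is our starting point.

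For \emph{linear} semigroups and unweighted data, neither doubling nor a kernel is needed. Stein's maximal theorem \cite[Chapter III]{Stein} gives (1) and (2), and the Hopf--Dunford--Schwartz theorem \cite[VIII.7]{DS} treats time averages in $L^1$. Extensions to analytic semigroups and jump inequalities can be found in \cite{LMX,MSZ}, and recent results on the constants in \cite{CHMNW,SS}. These arguments rely on linearity, through spectral theory, analytic interpolation or martingale dilations.

For \emph{nonlinear} semigroups, the closest results known to us are the following.
\begin{itemize}
\item[-] Brezis \cite{Brezis} proved Theorem~\ref{T-smooth} for $p=2$. B\'enilan and Crandall \cite{BC81,BC91} obtained it for all $p$ when $\cE$ is homogeneous of a degree other than $2$. Their scaling argument does not apply to non-homogeneous energies, nor to the heat flow of a metric measure space, whose energy has degree $2$.
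\item[-] Bruck \cite{Bruck} proved that the gradient flow of an even convex functional converges in norm as $t\to\infty$.
\item[-] Krengel and Lin \cite{KL} studied ergodic theorems for order preserving contractions of $L^1$. Krengel \cite{Krengel} showed that the pointwise ergodic theorem fails for general maps of this kind, and Theorem~\ref{T-counter} shows that it fails even for gradient flows. Wittmann \cite{Wittmann} proved a Hopf theorem for different, recursively defined, averages.
\item[-] Fatou theorems are known for particular equations on $\R^n$, for example \cite{DFK}. Bortz, Egert and Saari \cite{BES} showed that $H^*$ does not increase the energy for some degenerate parabolic flows on $\R^n$.
\end{itemize}
We know of no earlier $L^p$ maximal inequality or almost everywhere convergence theorem for general nonlinear Dirichlet forms. Our theorems cover:
\begin{enumerate}
\item[(a)] the heat flow of an arbitrary metric measure space \cite{AGS}, with no doubling, Poincar\'e or curvature condition, as well as its $q$-Laplace, total variation and minimal surface flows (Example~\ref{Ex-mms});
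\item[(b)] the heat flow of a Finsler manifold \cite{OS} with finite reversibility constant (Example~\ref{Ex-finsler});
\item[(c)] nonlocal equations such as the fractional $q$-Laplace flow, mixed local-nonlocal equations, and absorption terms (Example~\ref{Ex-nonlocal});
\item[(d)] all linear symmetric sub-Markovian semigroups (Example~\ref{Ex-linear}).
\end{enumerate}
We do not characterize weights as in \cite{HTV,BBD}, where the weight class is defined through the kernel. We make no claim about $H^*$ on $L^1$, or about (3) for $p>2$.

\subsection{Proof techniques and novelties}
The operator $H^*$ is not sublinear, so neither the Marcinkiewicz theorem nor the Banach principle applies. We therefore estimate truncations of the solution directly, and we obtain convergence by counting jumps.
\begin{itemize}
\item Along a lacunary sequence of times we form the running maximum $z$ of the truncated solution, going backwards in time. The Markov property bounds $\cE(z)$, and symmetry allows us to test the equation against $-\sigma z$ (Lemma~\ref{L-lac}). The telescoping sum follows the pathwise proof of Doob's inequality \cite{ABPST}. Testing against a reflected point is an idea from \cite{Bruck}. For jumps, the running maximum is replaced by the play operator of hysteresis theory \cite{KP}.
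\item The splitting into long and short jumps, and the dyadic chaining for the latter, are standard; see \cite{JSW}. Energy estimates give half a derivative in time, which just fails to control a supremum. We gain the missing amount by comparing $u$, at each time resolution, with a solution whose datum is truncated at a matching height (Lemma~\ref{L-inc}).
\item For Theorem~\ref{T-smooth} we prove that $\partial_tu$ has some fractional smoothness in time, with values in $L^p$. For $p=2$, regularity of this kind is due to Savar\'e \cite{Savare}. For $p\ne2$ we derive it from an inequality involving three points of the trajectory (Lemma~\ref{L-three}).
\item The example in Theorem~\ref{T-counter} is a chain of countercurrent heat exchangers made of one-way conductors. It moves the same heat through many disjoint sets with almost no loss of temperature.
\end{itemize}

Section~\ref{pre} collects the basic properties of the flow. Theorems~\ref{T-main} and~\ref{T-smooth} are proved in Sections~\ref{S-main} and~\ref{S-smooth}; the latter section uses only Section~\ref{pre}. Section~\ref{S-ex} contains the examples and the proof of Theorem~\ref{T-counter}. Section~\ref{S-nonhom} adds a forcing term.

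\section{Preliminaries}\label{pre}

In this section $\cE$ satisfies only (i) and (ii) of Assumption~\ref{A}.

\subsection{Notations and definitions}
We write $\ip fg=\int fg\,d\mu$ and $u'=\partial_tu$. Recall that $a\in\partial\cE(u)$ means that $\cE(u)<\infty$ and $\cE(z)\ge\cE(u)+\ip a{z-u}$ for all $z\in L^2$. For $\lambda>0$ put
\[
T_\lambda(r)=\max\{-\lambda,\min\{r,\lambda\}\},\qquad G_\lambda(r)=r-T_\lambda(r),\qquad j_\lambda(r)=\int_0^rT_\lambda(s)\,ds .
\]
Both $T_\lambda$ and $G_\lambda$ belong to $\cC$. We measure the data by
\[
K_f(\lambda)=\int_\cX\min\{f^2,\lambda|f|\}\,d\mu .
\]
Note that $\int j_\lambda(f)\,d\mu\le K_f(\lambda)$ and $\|T_\lambda f\|_2^2\le K_f(\lambda)$.

We use the following classical facts.

\begin{lemma}[Chapters II--IV in \cite{Brezis}]\label{L-Brezis}
For each $f\in L^2$ there is a unique $u\in C([0,\infty);L^2)$, locally Lipschitz on $(0,\infty)$, with $u(0)=f$ and $-u'(t)\in\partial\cE(u(t))$ for almost every $t$. It satisfies $\|u'(t)\|_2\le\|f\|_2/t$ almost everywhere, $\cE(u(t))<\infty$ for $t>0$, and
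\begin{equation}\label{energy}
\int_s^t\|u'(r)\|_2^2\,dr=\cE(u(s))-\cE(u(t)),\qquad 0<s<t .
\end{equation}
If $\cE(f)<\infty$, then $s=0$ is allowed. The resolvents $J_r=(I+r\partial\cE)^{-1}$, $r>0$, are single-valued maps defined on all of $L^2$. In $L^2$ we have $J_rf\to f$ as $r\to0$, and $J_{t/n}^nf\to S_tf$ as $n\to\infty$.
\end{lemma}

\subsection{Consequences of the Markov property}

\begin{lemma}\label{L-test}
Let $a\in\partial\cE(u)$, $\theta\in\cC$ and $\cE(z)<\infty$. Then
\begin{equation}\label{test}
\cE\big(z+\theta(u-z)\big)\le\cE(z)+\ip a{\theta(u-z)} .
\end{equation}
In particular,
\begin{equation}\label{test2}
-\ip a{\theta(u-z)}\le\cE(z)\qquad\text{and}\qquad\cE(\theta(u))\le\ip a{\theta(u)} .
\end{equation}
If also $b\in\partial\cE(z)$, then $\Psi(y)=\cE(z+y)-\cE(z)-\ip by$ is a nonlinear Dirichlet form, $a-b\in\partial\Psi(u-z)$, and
\begin{equation}\label{accr}
\ip{a-b}{\theta(u-z)}\ge0 .
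\end{equation}
\end{lemma}

\begin{proof}
Insert $\cE(u-\theta(u-z))\ge\cE(u)-\ip a{\theta(u-z)}$ into \eqref{markov} to get \eqref{test}. The inequalities \eqref{test2} follow from $\cE\ge0$ and from the choice $z=0$. The functional $\Psi$ is nonnegative, and \eqref{markov} is preserved by translations and by adding affine terms. The inclusion $a-b\in\partial\Psi(u-z)$ is immediate from the definition. The second inequality in \eqref{test2}, applied to $\Psi$, gives \eqref{accr}.
\end{proof}

\begin{proposition}\label{P-basic}
Let $f,g\in L^2$, and let $j:\R\to[0,\infty)$ be convex with $j(0)=0$. Then
\begin{equation}\label{contr}
\int j(S_tf-S_tg)\,d\mu\le\int j(f-g)\,d\mu,
\end{equation}
and the same holds with $J_t$ in place of $S_t$. Moreover, $u(t)=S_tf$ satisfies
\begin{equation}\label{apriori}
\int_0^\infty\cE(T_\lambda u(t))\,dt\le K_f(\lambda),\qquad\int_0^\infty t\,\|u'(t)\|_2^2\,dt\le\tfrac12\|f\|_2^2 .
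\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $j'\in\cC$. Then $y\mapsto\int j(y)\,d\mu$ is convex and $C^1$ on $L^2$, with gradient $j'(y)$. By \eqref{accr}, the left side of \eqref{contr} is nonincreasing in $t$. For the resolvent, write $f=J_tf+ta$ and $g=J_tg+tb$, and use convexity and \eqref{accr}. A general $j$ is the increasing limit of its Moreau envelopes, whose derivatives are positive multiples of elements of $\cC$.

By \eqref{test2}, $\cE(T_\lambda u)\le-\frac d{dt}\int j_\lambda(u)\,d\mu$, which gives the first bound in \eqref{apriori}. In the same way $\int_0^\infty\cE(u)\,dt\le\frac12\|f\|_2^2$. The second bound follows because $\int_s^\infty\|u'\|_2^2\,dt\le\cE(u(s))$.
\end{proof}

Since $S_t0=0$, \eqref{contr} shows that $S_t$ extends from $L^2\cap L^p$ to a contraction of $L^p$ for $1\le p<\infty$. Inequality \eqref{contr} persists for $f,g\in L^p$: multiply both functions by the indicators of an increasing sequence of sets of finite measure on which they are bounded, and use Fatou's lemma. The choice $j(r)=(r-c)_+$ gives the comparison principle
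\begin{equation}\label{comp}
f\le g+c\quad\Longrightarrow\quad S_tf\le S_tg+c\qquad(c\ge0).
\end{equation}

The extended semigroup is strongly continuous. It suffices to check this at $t=0$ for $f\in L^1\cap L^\infty$. Then $S_tf\to f$ in $L^2$ and $\|S_tf\|_q\le\|f\|_q$ for all $q$. Convergence in $L^p$ follows from H\"older's inequality if $p>1$, and from Scheff\'e's lemma if $p=1$.

Finally, $f\mapsto-S_t(-f)$ is the flow of the \emph{reflected form} $u\mapsto\cE(-u)$. The reflected form satisfies each condition of Assumption~\ref{A} that $\cE$ satisfies, with the same $\sigma$.

\section{Proof of Theorem \ref{T-main}}\label{S-main}

Throughout this section Assumption~\ref{A} holds in full, and constants may depend on $\sigma$. Until the final proof we take $f\in L^2$ and $u(t)=S_tf$. A tilde denotes logarithmic time: $\tilde u(s)=u(e^s)$. For $\tau\in[0,1]$, we write $\tilde u_\tau$ for the sequence $(\tilde u(\tau+k))_{k\in\Z}$.

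The first lemma is the only place where symmetry is used.

\begin{lemma}\label{L-lac}
Let $\lambda,\delta>0$ and $v=T_\lambda u$. Then
\[
\int_0^1\!\!\int_\cX\Big(\sup_{k\in\Z}\,(\tilde v(\tau+k))_+^2+\delta^2N_\delta(\tilde v_\tau)\Big)\,d\mu\,d\tau\le C\,K_f(\lambda).
\]
\end{lemma}

\begin{proof}
Fix $0=t_0<t_1<\dots<t_m$, and put $u_i=u(t_i)$ and $v_i=v(t_i)$. We treat two cases together:
\[
\text{(a)}\quad\theta(r)=r_+,\ \ \varepsilon=0;\qquad\qquad\text{(b)}\quad\theta=G_\varepsilon,\ \ \varepsilon=\delta/3 .
\]
Define $z_{m+1}=0$ and $z_i=z_{i+1}+\theta(v_i-z_{i+1})$ for $i=m,\dots,1$. The function $z_i$ lies between $z_{i+1}$ and $v_i$, so $|z_i|\le\lambda$. By \eqref{markov}, $\cE(v_i)\le\cE(u_i)<\infty$ for $i\ge1$, and
\begin{equation}\label{Ez}
\cE(z_i)\le\cE(z_{i+1})+\cE(v_i)\le\sum_{k=i}^m\cE(v_k).
\end{equation}
At a point where $z_i\ne z_{i+1}$ we have $v_i=z_i+\varepsilon\sgn(z_i-z_{i+1})$. Hence
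\begin{equation}\label{play}
v_i\,(z_i-z_{i+1})\ge\tfrac12z_i^2-\tfrac12z_{i+1}^2+\varepsilon|z_i-z_{i+1}| .
\end{equation}

For $r\in\R$ and $|z|\le\lambda$ let
\[
D(r,z)=j_{2\lambda}(r+\sigma z)-j_{2\lambda}(\sigma z).
\]
Then $\partial_zD(r,z)=\sigma\pi_z(r)$, where $\pi_z(r)$ is the point of $[-2\lambda-\sigma z,\,2\lambda-\sigma z]$ nearest to $r$. This interval contains $[-\lambda,\lambda]$ and is contained in $[-3\lambda,3\lambda]$.

If $z_i>z_{i+1}$, then $v_i>-\lambda$. Therefore $u_i\ge v_i$, and $\pi_z(u_i)\ge v_i$ for all $|z|\le\lambda$. In the same way, $\pi_z(u_i)\le v_i$ if $z_i<z_{i+1}$. Integrating in $z$ gives
\begin{equation}\label{Dz}
D(u_i,z_i)-D(u_i,z_{i+1})\ge\sigma\,v_i\,(z_i-z_{i+1}).
\end{equation}
On the other hand, \eqref{test2} and Assumption~\ref{A}(iii) show that
\[
\frac d{dt}\int D(u(t),z_i)\,d\mu=\ip{u'}{T_{2\lambda}(u+\sigma z_i)}\le\cE(-\sigma z_i)\le\cE(z_i).
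\]
Together with \eqref{Ez}, this yields
\begin{equation}\label{Du}
\sum_{i=1}^m\int\big(D(u_i,z_i)-D(u_{i-1},z_i)\big)\,d\mu\le\sum_{i=1}^m(t_i-t_{i-1})\,\cE(z_i)\le\sum_{k=1}^mt_k\,\cE(v_k).
\end{equation}

Summation by parts gives
\[
\sum_{i=1}^m\big(D(u_i,z_i)-D(u_i,z_{i+1})\big)=\sum_{i=1}^m\big(D(u_i,z_i)-D(u_{i-1},z_i)\big)+D(f,z_1)-D(u_m,0).
\]
Here $D(u_m,0)\ge0$, and
\[
D(f,z_1)\le j_{2\lambda}(f)+\sigma|z_1|\,|T_{3\lambda}f|\le j_{2\lambda}(f)+\tfrac\sigma4z_1^2+(T_{3\lambda}f)^2 .
\]
Combining this with \eqref{play}, \eqref{Dz} and \eqref{Du}, we obtain
\begin{equation}\label{doob}
\frac\sigma4\|z_1\|_2^2+\sigma\varepsilon\sum_{i=1}^m\|z_i-z_{i+1}\|_1\le5K_f(\lambda)+\sum_{k=1}^mt_k\,\cE(v_k).
\end{equation}

In case (a), $z_1=\max_{1\le i\le m}(v_i)_+$. In case (b), $|v_i-z_i|\le\varepsilon$ for $1\le i\le m$, so a jump of $(v_i)$ larger than $\delta$ forces a jump of $(z_i)$ larger than $\varepsilon$. Thus $\varepsilon N_\delta\big((v_i)_{i=1}^m\big)\le\sum_i|z_i-z_{i+1}|$.

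Apply \eqref{doob} to finite sets of times increasing to $\{e^{\tau+k}:k\in\Z\}$, and integrate in $\tau$. The lemma follows, since by \eqref{apriori}
\[
\int_0^1\sum_{k\in\Z}e^{\tau+k}\,\cE\big(v(e^{\tau+k})\big)\,d\tau=\int_0^\infty\cE(v(t))\,dt\le K_f(\lambda).\qedhere
\]
\end{proof}

Next we estimate the time increments of $u$, after truncating it around a second solution.

\begin{lemma}\label{L-inc}
Let $g\in L^2$, $U(t)=S_tg$, $\lambda>0$ and $y=U+T_\lambda(u-U)$. Then for $0<h\le1$
\[
\int_\R\|\tilde y(s+h)-\tilde y(s)\|_2^2\,ds\le C\,h\,K_{f-g}(\lambda)+C\,h^2\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $d=u-U$. For $t>0$ let $r=(e^h-1)t$, so that $r\le2ht$. We compare both $y(t+r)$ and $y(t)$ with $S_ry(t)$.

Let $m(t)=\|G_\lambda d(t)\|_1=\|u(t)-y(t)\|_1$. By \eqref{contr} this function is nonincreasing, and $\lambda m(0)\le K_{f-g}(\lambda)$. By \eqref{contr} and \eqref{comp},
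\[
\|u(t+r)-S_ry(t)\|_1\le m(t),\qquad|S_ry(t)-U(t+r)|\le\lambda .
\]
The value $y(t+r)$ is the point of $[U(t+r)-\lambda,\,U(t+r)+\lambda]$ nearest to $u(t+r)$, and $S_ry(t)$ lies in the same interval. Hence, pointwise,
\[
|u(t+r)-S_ry(t)|=|u(t+r)-y(t+r)|+|y(t+r)-S_ry(t)|,
\]
and the last term is at most $2\lambda$. It follows that
\begin{equation}\label{inc1}
\|y(t+r)-S_ry(t)\|_2^2\le2\lambda\big(m(t)-m(e^ht)\big).
\end{equation}

Now let $\beta(t)=-\ip{d'(t)}{T_\lambda d(t)}$. Then $\beta\ge0$ by \eqref{accr}, and $\int_0^\infty\beta\,dt\le\int j_\lambda(f-g)\,d\mu$. For almost every $t$, \eqref{test} gives
\[
\cE(y(t))\le\cE(U(t))-\ip{u'(t)}{T_\lambda d(t)},
\]
while $\cE(z)\ge\cE(U(t))-\ip{U'(t)}{z-U(t)}$ for all $z$. Subtracting, we find
\[
\cE(y(t))-\cE(z)\le\beta(t)+\ip{U'(t)}{z-y(t)} .
\]
Take $z=S_ry(t)$. By the Cauchy--Schwarz inequality and \eqref{energy}, $\|z-y(t)\|_2^2\le r\big(\cE(y(t))-\cE(z)\big)$. Therefore
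\begin{equation}\label{inc2}
\|S_ry(t)-y(t)\|_2^2\le2r\beta(t)+r^2\|U'(t)\|_2^2\le4ht\,\beta(t)+4h^2t^2\|U'(t)\|_2^2 .
\end{equation}
Integrate \eqref{inc1} and \eqref{inc2} against $dt/t$. The lemma follows from $\int_0^\infty(m(t)-m(e^ht))\,dt/t\le h\,m(0)$ and from \eqref{apriori} applied to $U$.
\end{proof}

To combine the two lemmas, we set
\[
M=\max\{H^*|f|,\,H^*(-|f|)\},\qquad\Sigma(\lambda)=\Big(\sum_{n\ge0}\sqrt{2^{-n}K_f(2^n\lambda)}\Big)^2 .
\]
By \eqref{comp}, $|S_tg|\le M$ whenever $|g|\le|f|$.

\begin{proposition}\label{P-key}
For all $\lambda,\delta>0$,
\[
\|\min\{M,\lambda\}\|_2^2+\delta^2\int_{\{M\le\lambda\}}N_\delta(u)\,d\mu\le C\,\Sigma(\lambda).
\]
\end{proposition}

\begin{proof}
For $n\ge0$ let $g_n=T_{2^n\lambda}f$, $U_n(t)=S_tg_n$ and $y_n=U_n+T_{2\lambda}(u-U_n)$. We have
\[
K_{f-g_n}(2\lambda)\le2^{1-n}K_f(2^n\lambda),\qquad\|g_n\|_2^2\le K_f(2^n\lambda).
\]
For a function $\phi$ on $\R$ put
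\[
V_{n,\tau}(\phi)=\Big(\sum_{s\in\tau+2^{-n}\Z}|\phi(s+2^{-n})-\phi(s)|^2\Big)^{1/2}.
\]
Lemma~\ref{L-inc}, with height $2\lambda$ and $h=2^{-n}$, gives
\[
\int_0^1\|V_{n,\tau}(\tilde y_n)\|_2^2\,d\tau=2^n\int_\R\|\tilde y_n(s+2^{-n})-\tilde y_n(s)\|_2^2\,ds\le C\,2^{-n}K_f(2^n\lambda).
\]
By Minkowski's inequality, $Q_\tau=\sum_{n\ge0}V_{n,\tau}(\tilde y_n)$ satisfies
\begin{equation}\label{Q}
\int_0^1\|Q_\tau\|_2^2\,d\tau\le C\,\Sigma(\lambda).
\end{equation}

Call an interval \emph{short} if it is contained in some $[\tau+k,\tau+k+1]$. If $\phi$ is continuous and $[s_i,t_i]$ are non-overlapping short intervals, then
\[
\Big(\sum_i|\phi(t_i)-\phi(s_i)|^2\Big)^{1/2}\le\sqrt2\,\sum_{n\ge0}V_{n,\tau}(\phi).
\]
Indeed, by continuity we may assume that the endpoints lie in $\bigcup_n(\tau+2^{-n}\Z)$. Each interval is then a union of non-overlapping intervals of these grids, at most two of each length, and Minkowski's inequality applies.

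Every bounded interval splits into at most two short intervals and one interval with endpoints in $\tau+\Z$. Consequently,
\begin{align}
\sup_\R\phi&\le\sup_k\phi(\tau+k)+\sqrt2\,\sum_nV_{n,\tau}(\phi),\label{chain1}\\
\delta^2N_\delta(\phi)&\le\delta^2N_{\delta/3}(\phi|_{\tau+\Z})+18\Big(\sum_nV_{n,\tau}(\phi)\Big)^2.\label{chain2}
\end{align}

Suppose first that $f\ge0$. Then $0\le U_n\le u$, so $T_\lambda u=T_\lambda y_n$ and $V_{n,\tau}(T_\lambda\tilde u)\le V_{n,\tau}(\tilde y_n)$ for every $n$. Apply \eqref{chain1} to $\phi=T_\lambda\tilde u(x,\cdot)$, square, and integrate in $x$ and $\tau$. Lemma~\ref{L-lac} and \eqref{Q} give $\|\min\{H^*f,\lambda\}\|_2^2\le C\Sigma(\lambda)$. For general $f$, apply this to $|f|$, once for $\cE$ and once for the reflected form. This proves the bound for $M$.

On $\{M\le\lambda\}$ we have $|u|\le\lambda$ and $|U_n|\le\lambda$ at all times, so $u=T_\lambda u=y_n$ for every $n$. The bound for $N_\delta(u)$ now follows from \eqref{chain2}, Lemma~\ref{L-lac} and \eqref{Q}.
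\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-main}}]
It suffices to prove the inequalities in (1), (3) and (4) for $f\in L^p\cap L^2$. Indeed, $H^*$, $N_\delta$ and $A^*$ can be computed along rational times. They are lower semicontinuous under convergence, at those times, of the solutions or of their averages. So Fatou's lemma applies along a subsequence of any approximating sequence.

\smallskip
\emph{Statements {\rm(1)} and {\rm(3)}.} For $p=2$ we have $\Sigma(\lambda)\le C\|f\|_2^2$, and we let $\lambda\to\infty$ in Proposition~\ref{P-key}.

Let $1<p<2$. Proposition~\ref{P-key} and Chebyshev's inequality give
\[
\mu\{H^*f>\lambda\}+\mu\{\delta N_\delta(u)^{1/2}>\lambda\}\le C\lambda^{-2}\,\Sigma(\lambda).
\]
Also
\[
\int_0^\infty2^{-n}K_f(2^n\lambda)\,\lambda^{p-3}\,d\lambda=\frac{2^{-n(p-1)}}{(p-1)(2-p)}\,\|f\|_p^p .
\]
By Minkowski's inequality, $\int_0^\infty\Sigma(\lambda)\lambda^{p-3}\,d\lambda\le C_p\|f\|_p^p$. This proves (1) and (3) in this range.

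Let $p>2$. By comparison and reflection we may assume that $f\ge0$. By \eqref{comp},
\begin{equation}\label{top}
(S_tf-\lambda)_+\le S_t\big((f-\lambda)_+\big).
\end{equation}
The case $p=2$ then gives $\|(H^*f-\lambda)_+\|_2^2\le C\|(f-\lambda)_+\|_2^2$. Integration against $\lambda^{p-3}\,d\lambda$ proves (1).

\smallskip
\emph{Statement {\rm(2)}.} If $p\le2$, then by (3), for almost every $x$, the count $N_\delta(u)(x)$ is finite for all rational $\delta>0$. Hence $u(x,t)$ has finite limits at $0$ and at $\infty$. If $p>2$, then $G_\varepsilon f\in L^2$ for every $\varepsilon>0$, and $|S_tf-S_tG_\varepsilon f|\le\varepsilon$ by \eqref{comp}. So the limits exist in this case too. The limit at $0$ is $f$, by strong continuity.

\smallskip
\emph{The inequality in {\rm(4)}.} Again we may assume that $f\ge0$. Let $I_k=[k,k+1]$, $v=T_\lambda u$ and
\[
\rho_\lambda(x)=\sup_{k\in\Z}\big|\{s\in I_k:\tilde u(x,s)>\lambda\}\big| .
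\]
The Sobolev embedding $H^{1/4}(I_k)\subset L^4(I_k)$ (see \cite{DPV}) states that
\[
\|\phi\|_{L^4(I_k)}^2\le C\|\phi\|_{L^2(I_k)}^2+C\int_{I_k}\!\int_{I_k}\frac{|\phi(s)-\phi(s')|^2}{|s-s'|^{3/2}}\,ds\,ds' .
\]
Applied to $\phi=\tilde v(x,\cdot)$, it gives
\[
\lambda^2\rho_\lambda^{1/2}\le C\int_0^1\sup_k\tilde v(\tau+k)^2\,d\tau+C\int_0^1\!\!\int_\R|\tilde v(s+h)-\tilde v(s)|^2\,ds\,\frac{dh}{h^{3/2}} .
\]
We integrate over $\cX$, using Lemma~\ref{L-lac}, Lemma~\ref{L-inc} with $g=0$, and $K_f(\lambda)\le\lambda\|f\|_1$. The result is
\[
\int\rho_\lambda^{1/2}\,d\mu\le C\|f\|_1/\lambda .
\]
Next, $|\{r\in(0,t):u(r)>\lambda\}|\le\sum_{k<\log t}e^{k+1}\rho_\lambda\le5t\rho_\lambda$. Since $u\le\lambda+\sum_{n\ge0}2^n\lambda\,\chi_{\{u>2^n\lambda\}}$, we get
\[
A^*f\le\lambda+5\lambda\sum_{n\ge0}2^n\rho_{2^n\lambda}.
\]
Thus $\sum_n2^{n/2}\rho_{2^n\lambda}^{1/2}>5^{-1/2}$ on $\{A^*f>2\lambda\}$. The integral of this sum is at most $C\sum_n2^{-n/2}\|f\|_1/\lambda$, which proves the weak type inequality.

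\smallskip
\emph{The limits in {\rm(4)}.} Let $f\in L^1$. For $g\in L^1\cap L^2$, statements (1) and (2) show that $S_tg$ converges in $L^2$ as $t\to\infty$. Since $\|S_tf-S_tg\|_1\le\|f-g\|_1$, it follows that $S_tf$ converges in measure to some $f_\infty$. Fatou's lemma gives $f_\infty\in L^1$.

Lemma~\ref{L-lac} remains true for $f\in L^1$. To see this, approximate $f$ by $T_nf$, pass to a subsequence along which the solutions converge for almost every $(x,t)$, and use Fatou's lemma. Hence, for fixed $\lambda$ and almost every $(x,\tau)$, the sequence $T_\lambda\tilde u(x,\tau+k)$ converges as $k\to-\infty$. Its limit must be $T_\lambda f(x)$, by convergence in measure.

By dominated convergence, $\int_{I_k}|T_\lambda\tilde u-T_\lambda f|\,ds\to0$ almost everywhere as $k\to-\infty$. Therefore $\frac1t\int_0^t|T_\lambda u-T_\lambda f|\,ds\to0$ as $t\to0$. Inequality \eqref{top} and its reflection hold for data of either sign, and they now give
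\[
\limsup_{t\to0}\frac1t\int_0^t|u-f|\,ds\le|G_\lambda f|+A^*\big((f-\lambda)_+\big)+A^*\big(-(-f-\lambda)_+\big).
\]
By the weak type inequality, the right side tends to $0$ in measure as $\lambda\to\infty$. The same argument with $k\to+\infty$ and $f_\infty$ proves the second limit.
\end{proof}

\section{Proof of Theorem \ref{T-smooth}}\label{S-smooth}

The case $p=2$ is contained in Lemma~\ref{L-Brezis}, so we assume that $p\ne2$. Write $r\pw=|r|^{p-2}r$ and $\nu=\min\{p-1,1\}$.

\begin{lemma}\label{L-three}
Let $\Psi$ be a nonlinear Dirichlet form. Suppose that $b\in\partial\Psi(y)$ and $B\in\partial\Psi(Y)$, where $y,Y,b,B\in L^2\cap L^p$. Then for every $L\ge4$
\begin{align*}
\ip{B-b}{(y-\tfrac12Y)\pw}\le{}&\tfrac32L^{|p-2|}\Big(\ip b{y\pw}+\ip B{Y\pw}\Big)\\
&+C_pL^{-\nu}\int(|b|+|B|)(|y|+|Y|)^{p-1}\,d\mu .
\end{align*}
\end{lemma}

\begin{proof}
For $\lambda>0$ choose a height $\kappa$ and functions $\theta,\eta,\omega\in\cC$ as follows:
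\[
\begin{array}{lllll}
p<2:&\kappa=L\lambda,&\theta=T_\lambda,&\eta=T_\kappa,&\omega=T_{\kappa/2};\\[2pt]
p>2:&\kappa=\lambda/L,&\theta=G_\lambda,&\eta=G_\kappa,&\omega=G_\kappa .
\end{array}
\]
In both cases $\omega(r-\frac12\eta(r))=\frac12\eta(r)$ for all $r$. Put $\hat y=\eta(y)$, $\hat Y=\eta(Y)$ and
\[
q=\theta(y-\tfrac12Y),\qquad\hat q=\theta(\hat y-\tfrac12\hat Y),\qquad\xi=\tfrac12\hat Y+\hat q .
\]
We approximate $q$ by the two test functions
\[
q_1=\theta(y-\tfrac12\hat Y),\qquad q_2=\tfrac12\hat Y-\omega(Y-\xi).
\]
By \eqref{test2}, convexity and \eqref{markov},
\[
\Psi(\hat y)\le\ip b{\hat y},\qquad\Psi(\tfrac12\hat Y)\le\tfrac12\ip B{\hat Y},\qquad\Psi(\xi)\le\Psi(\hat y)+\Psi(\tfrac12\hat Y).
\]
Again by \eqref{test2}, $-\ip b{q_1}\le\Psi(\frac12\hat Y)$ and $\ip B{q_2}\le\frac12\ip B{\hat Y}+\Psi(\xi)$. Hence
\begin{equation}\label{three1}
\ip{B-b}q\le\tfrac32\big(\ip b{\hat y}+\ip B{\hat Y}\big)+\int(|b|+|B|)\max_{i=1,2}|q-q_i|\,d\mu .
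\end{equation}
To estimate the last term, let $m=|y|+|Y|$ and $Z=Y-\frac12\hat Y$. Note that $q_2=\omega(Z)-\omega(Z-\hat q)$.

\noindent\textbf{Case 1.} Let $p<2$. Then $|q|,|q_1|,|q_2|\le\lambda$ everywhere. Where $m\le\kappa/2$ we have $\hat y=y$, $\hat Y=Y$ and $|Z|+|\hat q|\le\kappa/4+\lambda\le\kappa/2$, so $q_1=q_2=q$. Therefore
\[
|q-q_i|\le2\lambda\,\chi_{\{m>L\lambda/2\}} .
\]

\noindent\textbf{Case 2.} Let $p>2$. Since $|G_\kappa(r)-r|\le\kappa$, we have $|q-q_1|\le\kappa/2$, $|q-\hat q|\le3\kappa/2$ and $|q_2-\hat q|\le2\kappa$ everywhere. Where $m\le\lambda$, the functions $q,\hat q,q_1,q_2$ all vanish. Therefore
\[
|q-q_i|\le4\lambda L^{-1}\,\chi_{\{m>\lambda\}} .
\]

In both cases $\int_0^\infty\max_i|q-q_i|\,\lambda^{p-3}\,d\lambda\le C_pL^{-\nu}m^{p-1}$. With $c_p=((p-1)|p-2|)^{-1}$, we also have in both cases
\[
\int_0^\infty\theta(r)\,\lambda^{p-3}\,d\lambda=c_p\,r\pw,\qquad\int_0^\infty\eta(r)\,\lambda^{p-3}\,d\lambda=c_p\,L^{|p-2|}\,r\pw .
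\]
It remains to integrate \eqref{three1} against $\lambda^{p-3}\,d\lambda$. H\"older's inequality justifies the use of Fubini's theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-smooth}}]
We shall prove that
\begin{equation}\label{lip}
\|S_{t+h}f-S_tf\|_p\le C_p\,\frac ht\,\|f\|_p\qquad(t,h>0).
\end{equation}
This suffices, because Lipschitz curves in the reflexive space $L^p$ are differentiable almost everywhere and are the integrals of their derivatives. Integrating a jointly measurable version of the derivative also gives the continuous representative used in the introduction.

By contractivity it is enough to prove \eqref{lip} on a dense set. We take $f=J_\varepsilon g$ with $g\in L^1\cap L^\infty$. As $\varepsilon\to0$ these functions converge to $g$ in $L^2$ and stay bounded in $L^1\cap L^\infty$, so they converge in $L^p$. The function $a=(g-f)/\varepsilon$ belongs to $\partial\cE(f)\cap L^p$. Since $f=J_r(f+ra)$, we have $\|J_rf-f\|_p\le r\|a\|_p$. The exponential formula and Fatou's lemma give $\|S_tf-f\|_p\le t\|a\|_p$.

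Thus $u(t)=S_tf$ is Lipschitz from $[0,\infty)$ to $L^p$. Its derivative in $L^p$ agrees almost everywhere with its derivative in $L^2$. By contractivity, $\|u'(s)\|_p$ is nonincreasing on the set where it exists. Put
\[
W(t)=\operatorname*{ess\,sup}_{s>t}\|u'(s)\|_p\le\|a\|_p,\qquad w_h(s)=\frac{u(s+h)-u(s)}h .
\]

Fix $0<h\le t$. For almost every $(s,r)\in(t,2t)\times(0,h)$ we apply Lemma~\ref{L-three} to the form $\Psi$ of Lemma~\ref{L-test}, based at $u(s)$ with subgradient $-u'(s)$. We take
\begin{align*}
y&=u(s+r)-u(s),& b&=u'(s)-u'(s+r),\\
Y&=u(s+2r)-u(s),& B&=u'(s)-u'(s+2r).
\end{align*}
These functions satisfy
\[
B-b=\partial_r(y-\tfrac12Y),\qquad b=-\partial_sy,\qquad B=-\partial_sY .
\]
Also $\|y\|_p+\|Y\|_p\le3rW(t)$ and $\|b\|_p+\|B\|_p\le4W(t)$. The lemma therefore gives
\[
\partial_r\|y-\tfrac12Y\|_p^p\le-\tfrac32L^{|p-2|}\,\partial_s\big(\|y\|_p^p+\|Y\|_p^p\big)+C_pL^{-\nu}r^{p-1}W(t)^p .
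\]
The function $y-\frac12Y$ vanishes at $r=0$ and equals $h(w_h-w_{2h})(s)$ at $r=h$. Integrating in $s$ and $r$, we obtain
\[
\frac1t\int_t^{2t}\|w_h-w_{2h}\|_p^p\,ds\le C_p\Big(L^{|p-2|}\,\frac ht+L^{-\nu}\Big)W(t)^p .
\]
Choose $L=4(t/h)^{1/p}$. Since $|p-2|<p$, there is $\gamma=\gamma(p)>0$ such that
\begin{equation}\label{besov}
\Big(\frac1t\int_t^{2t}\|w_h-w_{2h}\|_p^p\,ds\Big)^{1/p}\le C_p\Big(\frac ht\Big)^\gamma W(t).
\end{equation}

As $h\to0$, $w_h\to u'$ in $L^p((t,2t);L^p)$. Also $\|w_h\|_p\le2\|f\|_p/h$. Summing \eqref{besov} over the steps $h/2,h/4,\dots$, we find
\[
W(2t)\le\Big(\frac1t\int_t^{2t}\|u'\|_p^p\,ds\Big)^{1/p}\le\frac{2\|f\|_p}h+C_p\Big(\frac ht\Big)^\gamma W(t).
\]
Take $h=ct$, where $c=c(p)\in(0,1]$ is so small that $C_pc^\gamma\le\frac14$. Then
\[
2tW(2t)\le4c^{-1}\|f\|_p+\tfrac12\,tW(t)\qquad\text{for all }t>0 .
\]
Since $tW(t)\to0$ as $t\to0$, iteration gives $tW(t)\le8c^{-1}\|f\|_p$. This implies \eqref{lip}.
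\end{proof}

\section{Examples}\label{S-ex}

\subsection{Energies satisfying Assumption \ref{A}}
In the first three examples the Markov property comes from the inequality
\begin{equation}\label{mix}
\phi\big((1-\vartheta)a+\vartheta b\big)+\phi\big(\vartheta a+(1-\vartheta)b\big)\le\phi(a)+\phi(b),\qquad0\le\vartheta\le1,
\end{equation}
which holds for every convex $\phi$. The verifications are well known \cite{BC91,CG,AGS}, and we recall them briefly.

\begin{example}[metric measure spaces]\label{Ex-mms}
Let $(\cX,d)$ be a complete separable metric space, and let $\mu$ be a Borel measure that is finite on bounded sets. Let $\phi(x,r)\ge0$ be convex and nondecreasing in $r\ge0$, with $\phi(x,0)=0$, and suppose that each $\phi(\cdot,r)$ is integrable on bounded sets. Write
\[
\lip u(x)=\limsup_{y\to x}\frac{|u(y)-u(x)|}{d(x,y)},
\]
with the value $0$ at isolated points. Define
\[
\cE(u)=\inf\,\liminf_{n\to\infty}\int_\cX\phi(x,\lip u_n(x))\,d\mu(x),
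\]
where the infimum runs over all sequences of Lipschitz functions with bounded support that converge to $u$ in $L^2$. This functional is even and satisfies (i).

If $u,v$ are Lipschitz, $\theta\in\cC\cap C^1$ and $\vartheta=\theta'(u-v)$, the mean value theorem gives
\[
\lip(u-\theta(u-v))\le(1-\vartheta)\lip u+\vartheta\lip v,\qquad
\lip(v+\theta(u-v))\le\vartheta\lip u+(1-\vartheta)\lip v .
\]
So \eqref{mix} yields \eqref{markov} for such $\theta$. The general case follows by approximation and lower semicontinuity.

The choice $\phi=r^2/2$ gives the Cheeger energy, whose gradient flow is the \textit{\textbf{heat flow}} of $(\cX,d,\mu)$ \cite{AGS}. Thus the heat flow of every such space converges almost everywhere to its $L^p$ data, $1<p<\infty$, and the constants in Theorems~\ref{T-main} and~\ref{T-smooth} do not depend on the space. The choices $r^q/q$, $r$ and $\sqrt{1+r^2}-1$ give the $q$-Laplace, total variation and minimal surface flows. Variable exponent, double phase and exponential energies are included as well.
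\end{example}

\begin{example}[Finsler manifolds]\label{Ex-finsler}
Let $\cX$ be a Finsler manifold with a smooth positive measure $\mu$ and dual norm $F^*$. Let $\cE$ be the lower semicontinuous envelope of $\frac12\int F^*(x,du)^2\,d\mu$, $u\in C_c^1(\cX)$. The chain rule and \eqref{mix} give (ii) as above. If $F^*(x,-\xi)\le\Lambda F^*(x,\xi)$ for all $(x,\xi)$, then (iii) holds with $\sigma=1/\Lambda$.
\end{example}

\begin{example}[nonlocal operators and absorption]\label{Ex-nonlocal}
Let
\[
\cE(u)=\iint\phi\big(x,y,u(x)-u(y)\big)\,d\mu(x)\,d\mu(y),
\]
where $\phi\ge0$ is measurable, finite and convex in the last variable, and $\phi(x,y,0)=0$. Lower semicontinuity follows from Fatou's lemma. With $a=u(x)-u(y)$ and $b=v(x)-v(y)$, the difference of the values of $\theta(u-v)$ at $x$ and $y$ equals $\vartheta(a-b)$ for some $\vartheta\in[0,1]$. So \eqref{mix} gives (ii).

Hence $\cE$ is a nonlinear Dirichlet form whenever it is finite on a dense set, and it satisfies (iii) if $\phi$ is even in the last variable. The \textit{\textbf{fractional $q$-Laplacian}} on $\R^n$ corresponds to $\phi=|r|^q|x-y|^{-n-sq}$, $0<s<1$.

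Finite sums of forms satisfying Assumption~\ref{A} again satisfy it, provided they are finite on a dense set. This covers mixed local-nonlocal equations. Adding $\frac1{\alpha+1}\int|u|^{\alpha+1}\,d\mu$ inserts the absorption term $|u|^{\alpha-1}u$, with any $\alpha\ge1$, on the left side of \eqref{heat}.
\end{example}

\begin{example}[linear semigroups]\label{Ex-linear}
Let $\cE$ be a quadratic Dirichlet form. By the parallelogram law, \eqref{markov} is equivalent to $\cE(w-2\theta(w))\le\cE(w)$ for $w=u-v$. This holds because $r\mapsto r-2\theta(r)$ is a normal contraction. So Sections~\ref{S-main} and~\ref{S-smooth} also give real-variable proofs of Stein's two theorems.
\end{example}

\subsection{An energy without symmetry}
We begin the proof of Theorem~\ref{T-counter} with a finite model.

\begin{lemma}\label{L-finite}
For each $N\ge2$ there are a finite set $Y$ with the uniform probability, a subset $Y_0$ of measure at most $2/N$, and a form
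\[
\cE(u)=\sum_{k=1}^mc_k\,\big(u(x_k)-u(y_k)\big)_+^2,\qquad c_k>0,
\]
such that every $y\in Y$ has a time $t_y>0$ with $\frac1{t_y}\int_0^{t_y}S_s\chi_{Y_0}(y)\,ds\ge1-1/N$.
\end{lemma}

\begin{proof}
Let $P(i,j)$ be the probability that a fair coin shows $j$ heads before it shows $i$ tails. For $i,j\ge1$ we have $P(i,0)=1$, $P(0,j)=0$ and
\[
P(i,j)=\tfrac12\big(P(i,j-1)+P(i-1,j)\big).
\]
Also, $P$ is nondecreasing in $i$ and nonincreasing in $j$.

Let $Y$ be a disjoint union of layers $Y_0,\dots,Y_N$ of sizes $n_\ell=(2N-\ell)n$. The measure of $Y_0$ is at most $2/N$. Put $\gamma_0=1$ and $\gamma_\ell=\gamma_{\ell-1}P(n_{\ell-1},n_\ell)$. By the law of large numbers we can fix $n$ so large that $\gamma_N>1-1/N$.

We describe a finite procedure in $N$ rounds. Round $\ell$ starts from the function $\gamma_{\ell-1}\chi_{Y_{\ell-1}}$. Enumerate $Y_{\ell-1}=\{a_i\}$ and $Y_\ell=\{b_j\}$, and run through the pairs $(i,j)$ in lexicographic order. At each step, replace the values at $a_i$ and $b_j$ by their mean. By induction, this step changes the values $\gamma_{\ell-1}P(i,j-1)$ at $a_i$ and $\gamma_{\ell-1}P(i-1,j)$ at $b_j$ into $\gamma_{\ell-1}P(i,j)$.

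During the round, the values on $Y_{\ell-1}$ therefore never increase and those on $Y_\ell$ never decrease. At its end the function is at least $\gamma_\ell\chi_{Y_\ell}$, which is the starting function of the next round.

Number all steps by $k=1,\dots,m$. Let $(x_k,y_k)=(a_i,b_j)$ be the pair used in step $k$, and let $g_k$ and $f_k$ be the functions before and after that step. Put $f_0=\chi_{Y_0}$. Then
\begin{itemize}
\item[(a)] $g_k\le f_{k-1}$ and $g_k(x_k)\ge g_k(y_k)$;
\item[(b)] $g_k(x_i)\le g_k(y_i)$ and $f_k(x_i)\le f_k(y_i)$ for all $i<k$.
\end{itemize}
For a step $i$ in the same round, (b) follows from the monotonicity just noted. For a step in an earlier round, it holds because the value at $x_i$ is $0$.

Take $c_k=\varepsilon^k/(2|Y|)$, where $\varepsilon\to0$ and all else is fixed. By Example~\ref{Ex-nonlocal}, $\cE$ is a nonlinear Dirichlet form. Its gradient in $L^2(Y)$ is
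\[
\sum_i\varepsilon^i\,\big(u(x_i)-u(y_i)\big)_+\,(\chi_{\{x_i\}}-\chi_{\{y_i\}}).
\]
By (a), the path $\zeta(t)=f_k+e^{-2\varepsilon^kt}(g_k-f_k)$ is the gradient flow of the $k$th term alone. Along this path the terms with $i<k$ vanish by (b), and those with $i>k$ are $O(\varepsilon^{k+1})$. Monotonicity of the gradient gives $\|S_tg_k-\zeta(t)\|_2\le Ct\varepsilon^{k+1}$. Hence
\[
S_tg_k=f_k+o(1)\qquad\text{uniformly for }\ \tfrac12\varepsilon^{-k-1/3}\le t\le\varepsilon^{-k-2/3}.
\]
By (a), \eqref{comp}, the semigroup property and induction on $k$,
\[
S_tf_0\ge f_k-o(1)\qquad\text{uniformly for }\ \varepsilon^{-k-1/3}\le t\le\varepsilon^{-k-2/3}.
\]
Since $S_tf_0\ge0$, its average over $(0,\varepsilon^{-k-2/3})$ is at least $f_k-o(1)$. For $y\in Y_\ell$ with $\ell\ge1$, take $k$ to be the last step of round $\ell$, so that $f_k(y)\ge\gamma_N$, and fix $\varepsilon$ small. For $y\in Y_0$, take $t_y$ small.
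\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-counter}}]
For $i\ge1$ let $(Y^i,Y_0^i,\cE_i)$ be given by Lemma~\ref{L-finite} with $N=2^i$. Multiplying $\cE_i$ by a constant rescales time. So we may assume that all the times $t_y$ are smaller than $1/i$ when $i$ is even, and larger than $i$ when $i$ is odd.

Let $\cX=\prod_iY^i$ with the product measure. Let $\bar\cE_i(u)$ be obtained by applying $\cE_i$ in the $i$th variable and integrating over the others, and put $\cE=\sum_i\bar\cE_i$. This functional is convex, lower semicontinuous and positively homogeneous of degree $2$. It is finite on functions of finitely many variables, and it satisfies \eqref{markov}.

If $u$ depends only on the $i$th variable, then every $\bar\cE_k$ with $k\ne i$ attains its minimum $0$ at $u$. So the gradient of $\bar\cE_i$ at $u$ belongs to $\partial\cE(u)$. By uniqueness, $S_t$ acts on such functions as the flow of $\cE_i$.

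Let $E_i=\{x:x_i\in Y_0^i\}$ and $E=\bigcup_{i\ge i_0}E_i$. Then $\mu(E)\le2^{2-i_0}$, which is smaller than $\varepsilon$ for large $i_0$. By \eqref{comp}, $S_t\chi_{E_i}\le S_t\chi_E\le1$ for all $i\ge i_0$. The even indices give the assertion at $0$, and the odd indices give the assertion at $\infty$.
\end{proof}

\section{The nonhomogeneous equation}\label{S-nonhom}

We finally consider
\begin{equation}\label{nonhom}
\begin{cases}
\partial_tu+\partial\cE(u)\ni F\\
u(x,0)=f(x)
\end{cases},\qquad(x,t)\in\cX\times(0,R),
\end{equation}
with $f\in L^2$ and $F\in L^2(\cX\times(0,R))$. We write $\|F\|$ for the norm in the latter space. By \cite[Lemme 3.1 and Th\'eor\`eme 3.6]{Brezis}, this problem has a unique strong solution, and
\begin{equation}\label{nonhom-est}
\|u(t)-S_tf\|_2\le\int_0^t\|F(s)\|_2\,ds,\qquad\int_0^Rt\,\|u'(t)\|_2^2\,dt\le C\big(\|f\|_2^2+R\|F\|^2\big),
\end{equation}
with an absolute constant $C$. Duhamel's formula is not available here, but the result of the homogeneous case still carries over.

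\begin{theorem}
Let $\cE$ satisfy Assumption~\ref{A}. The solution of \eqref{nonhom} satisfies $\lim_{t\to0}u(x,t)=f(x)$ almost everywhere, and
\[
\Big\|\sup_{0<t<R}|u(t)|\Big\|_2\le C_\sigma\big(\|f\|_2+\sqrt R\,\|F\|\big).
\]
\end{theorem}

\begin{proof}
Let $d(t)=u(t)-S_tf$. By \eqref{nonhom-est}, $\int_0^R\|d\|_2^2\,dt/t\le R\|F\|^2$. By the Cauchy--Schwarz inequality, \eqref{nonhom-est} and \eqref{apriori},
\[
\int_\cX\!\int_0^R|\partial_t(d^2)|\,dt\,d\mu\le2\Big(\int_0^R\|d\|_2^2\,\frac{dt}t\Big)^{1/2}\Big(\int_0^Rt\,\|d'\|_2^2\,dt\Big)^{1/2}\le C\big(\|f\|_2^2+R\|F\|^2\big).
\]
So for almost every $x$ the function $d(x,t)^2$ has a limit as $t\to0$. The limit is $0$, because $\int_0^Rd(x,t)^2\,dt/t<\infty$. Hence also $\sup_td^2\le\int_0^R|\partial_t(d^2)|\,dt$. Both assertions now follow from Theorem~\ref{T-main}.
\end{proof}

\end{document}
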